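\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\algo}[1]{\underline{\sf #1}}

\title{Elementary Integration of Algebraic Functions with Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I_t=\int f(t,x,y)\,dx$ with $F(t,x,y)=0$, where $f$ and $F$ have algebraic
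coefficients. Davenport's problem is to find the values of $t$ for which $I_t$
is elementary. We give an algorithm which computes this set when $t$ varies on a
curve, in any genus and with no genericity assumption. This makes effective the
finiteness theorems of Masser and Zannier on elementary integration, on Pell's
equation and on torsion values of abelian schemes over a curve. With $14$
parameters, we prove that the existence of an elementary value is undecidable,
already for elliptic integrals.
\end{abstract}

\noindent{\bf Categories and Subject Descriptors: 68W30, 11G10, 11U05}

\bigskip

A family of algebraic integrals is an expression
$$I_t=\int\omega_t,\qquad \omega=f(x,y)\,dx,\qquad F(x,y)=0,$$
where the coefficients of the polynomial $F$ and of the rational fraction $f$ are
regular functions of a point $t$ of an irreducible affine variety $S$ over $\Qb$.
We take $F$ absolutely irreducible over $\Qb(S)$. We remove a proper closed subset
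of $S$, so that every $F_t$ is irreducible, involves $y$, and does not divide the
denominator of $f_t$. The number of parameters is $\dim S$. For a single algebraic
$t$, the algorithms of Risch and Trager \cite{Risch,Trager} decide whether $I_t$
is elementary, and Combot \cite{Combot} made this much faster for superelliptic
integrals. Our aim is to treat all values of $t$ at once.

\begin{defi}
A point $t\in S(\C)$ is called
\begin{itemize}
\item an \emph{elementary value} of $\omega$ if
$\omega_t=dG_0+\sum_i\lambda_i\,dG_i/G_i$, with $\lambda_i\in\C$ and $G_i$ rational
functions on the curve $F_t=0$. By Liouville's theorem this means that $I_t$ is
elementary.
\item a \emph{torsion value} of a section $\sigma$ of an abelian scheme over $S$
if $\sigma(t)$ has finite order.
\end{itemize}
When $\dim S=1$, a \emph{base change} replaces $S$ by a finite \'etale cover of a
smooth dense open subset. The finitely many points lost can be tested one by one.
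\end{defi}

Davenport \cite{Dav} asserted in 1981 that a one-parameter family which is not
elementary for generic $t$ has finitely many elementary values. Masser and Zannier
\cite{MZ} found counterexamples, which they call elusive, classified them, and
proved finiteness in all other cases. Their proof uses point counting in o-minimal
structures and does not come with a procedure for listing the values. We provide one.

\begin{thm}\label{thm1}
For any family with one parameter, algorithm \algo{ParametricIntegrate} computes
the set of elementary values, in one of the following forms.
\begin{enumerate}
\item A finite list of algebraic points.
\item The complement of such a list.
\item The union of such a list with an infinite set, namely the image in $S$ of
the torsion values of an explicit section of an elliptic scheme, defined after a
base change.
\end{enumerate}
In particular, one can decide whether this set is empty, finite or infinite.
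\end{thm}

The proof does not use the results of \cite{MZ} or o-minimality, so it also gives
a new proof of finiteness. Two difficulties have to be overcome, and a third one,
which appears with several parameters, cannot be.

\medskip
\textbf{Problem 1}. The residues of $\omega$ define divisors $D_1,\dots,D_m$.
Outside a computable finite set (Proposition \ref{reson}), an elementary value must
make all of them torsion. The test by reduction modulo two primes
\cite{Trager,Combot} works in one fibre, and gives no bound on the order when $t$
ranges over $\Qb$.

\begin{thm}\label{thm2}
Let $X\to S$ be a smooth projective family of connected curves over a curve, and
$D_1,\dots,D_m$ relative divisors of degree $0$, all defined over $\Qb$. Let $T$ be
the set of $t$ for which every $D_j(t)$ is torsion. After a base change, algorithm
\algo{TorsionValues} establishes one of the following.
\begin{enumerate}
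\item $T$ is finite, and it is listed.
\item $T=S$, with explicit identities $ND_j=\dv G_j$, $N\geq1$.
\item $T$ is infinite, and is the set of torsion values of a section $P$ of an
elliptic scheme $E$. There are explicit identities
$ND_j=\pi_j^*\big((P)-(O)\big)+\dv G_j$, with $N\geq1$ and morphisms $\pi_j:X\to E$.
\end{enumerate}
\end{thm}

We put $\pi_j^*=0$ when $\pi_j$ is constant on the fibres. Theorem \ref{thm2} is an
effective form of the relative Manin--Mumford theorem for curves \cite{MZ}. It
covers a section $\sigma$ of any projective abelian scheme over $S$: take for $X$ a
smooth curve cut out by hyperplanes, and for $D$ the restriction to $X$ of the
difference between a hyperplane section and its translate by $\sigma$. Applied to
the difference of the two points at infinity of $y^2=R(t,x)$, it finds the $t$ for
which the polynomial Pell equation $p^2-Rq^2=1$ has a solution with $q\ne0$.

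The effective results known to us concern elliptic curves. Schmidt \cite{Schmidt}
treats additive extensions of an elliptic scheme by a method which can be made
effective. Binyamini \cite{Bin} computes, in polynomial time, the simultaneous
torsion values of two independent sections of a non-isotrivial elliptic scheme. See
also \cite{BJST} for effective point counting and products of elliptic curves.

\medskip
\textbf{Problem 2}. Torsion is not sufficient. Once the logarithms are subtracted,
an integral of the first kind remains, and it has to vanish. In case 3 of Theorem
\ref{thm2} this is a condition on each of infinitely many values. We use the fact
that the remainder is a real analytic function of $t$. If it is not identically
zero, some disc contains no elementary value. All the Galois conjugates of an
elementary value then avoid this disc, and the next result bounds its degree.

\begin{thm}\label{thm3}
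Let $\sigma=(D_1,\dots,D_m)$ be defined over a number field $\K\subset\C$. Let
$U\subset S(\C)$ be a closed coordinate disc on which the differential of the Betti
map of $\sigma$ does not vanish. One can compute $C$ with the following property.
If an algebraic torsion value $t$ has no conjugate over $\K$ in some disc
$V\subset U$ of radius $r$, then
$$[\K(t):\K]\leq Cr^{-8},\qquad h(t)\leq C.$$
\end{thm}

Here $h$ is the Weil height, and the Betti map is recalled in Section \ref{betti}.
The height bound is Silverman's \cite{Sil}. Equidistribution of torsion values is
due to DeMarco--Mavraki \cite{DM}, K\"uhne \cite{Kuh} and Yuan--Zhang \cite{YZ};
what we need in addition is a polynomial rate with computable constants. This rate
also solves Problem 1, because the determinant method of Bombieri and Pila
\cite{BP} produces a disc of radius about $N^{-\varepsilon}$ without torsion values
of order $N$. The real analytic condition comes from the maximal compact subgroup
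of an additive extension, whose role in such questions was brought out in \cite{CMZ}.

\medskip
\textbf{Problem 3}. With several parameters, the residues and the poles can move
independently. Elementary integrability can then express that a parameter is an integer.

\begin{thm}\label{thm4}
There is a fixed elliptic curve for which no algorithm decides whether a family of
integrals on this curve, with $14$ parameters, has an elementary value.
\end{thm}

\section{Reduction of the Integral}

\subsection{Conventions}

Until Section \ref{several}, $S$ is a smooth curve. Its completion $\bar S$ has
genus $\gamma$ and is embedded in a projective space, which defines $h(t)$. All data
are defined over a number field $\K\subset\C$, enlarged when needed, and conjugates
and degrees are taken over $\K$. The letter $C$ denotes constants $\geq2$ which can
be computed from the data. They do not depend on $t$ or on the variables $n,N,r$
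below, and they may change at each occurrence.

We use freely the standard algorithms for function fields, the Nullstellensatz,
quantifier elimination over $\R$, Weil's height machine (whose constants are
computable), and the enumeration of the points of bounded degree and height. An
algebraic object which is known to exist, and whose defining properties are
decidable, can be found by enumeration. For instance the Jacobian of a curve $X$ of
genus $g$ is recognised as an abelian variety $J$ of dimension $g$ with a morphism
$X\to J$ whose sum map $X^g\to J$ has degree $g!$.

Integrals of algebraic differentials along paths, and their derivatives with respect
to parameters and endpoints, can be evaluated to any precision on explicit compact
sets. For real analytic functions built from them, we can therefore compute upper
bounds and certify that a value is nonzero. We never test such a value for equality
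with zero.

\subsection{Hermite reduction and residues}\label{hermite}

After a base change, the curves $F_t=0$ are birational to the fibres of a smooth
projective family $X\to S$ of genus $g$. The poles of $\omega$ are disjoint sections
$p_i$, of constant orders $n_i$. If $t$ is an elementary value, then $\omega_t-dG_0$
has only simple poles for some $G_0$ in the Riemann--Roch space of
$\sum(n_i-1)p_i$. This is a linear system with coefficients in $\K(S)$. If it has no
solution over $\K(S)$, it has none outside a computable finite set of $t$. Otherwise
we subtract $dG_0$. So we can assume that $\omega$ has only simple poles.

Choose a basis $b_1,\dots,b_m\in\mathcal O(S)$ of the $\Q$-span of the residues,
scaled so that the residue divisor is
$$\Res\omega=\sum_{j=1}^m b_jD_j$$
with integral divisors $D_j$. They have degree $0$, because the residues sum to
zero. Let $J\to S$ be the Jacobian of $X$, let $\sigma_j$ be the class of $D_j$, and put
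$$A=J^m,\qquad\sigma=(\sigma_1,\dots,\sigma_m).$$

On a compact Riemann surface, a divisor $D$ of degree $0$ with real coefficients is
the residue divisor of a unique differential $\eta_D$ with simple poles and purely
imaginary periods. We extend $D\mapsto\eta_D$ to complex coefficients by linearity.
By uniqueness, $\eta_{\dv G}=dG/G$ and $\eta_{\pi^*D}=\pi^*\eta_D$.

\begin{prop}\label{crit}
A differential $\omega$ with only simple poles, on a smooth projective curve $X$ over
$\C$, has an elementary integral if and only if
\begin{enumerate}
\item[(i)] the image of $\Res\omega$ in $\C\otimes_\Z\operatorname{Pic}^0(X)$ is zero, and
\item[(ii)] $\omega=\eta_{\Res\omega}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\omega=dG_0+\sum\lambda_i\,dG_i/G_i$, then $dG_0$ has only simple poles, so it
is zero, and (i), (ii) follow. Conversely (i) gives
$\Res\omega=\sum\lambda_i\dv G_i$, and then (ii) gives $\omega=\sum\lambda_i\,dG_i/G_i$.
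\end{proof}

\subsection{Heights}

Embed $A$ in $\PP^M_S$ by a symmetric, projectively normal embedding. After
shrinking $S$, duplication is given by quartic forms with coefficients in
$\mathcal O(S)$ and no common zero on $A$. The Nullstellensatz gives
$|h(2Q)-4h(Q)|\leq C(1+h(t))$ for $Q\in A_t(\Qb)$. So the N\'eron--Tate height satisfies
\begin{equation}\label{tate}
|\hat h(Q)-h(Q)|\leq C(1+h(t)).
\end{equation}
We do the same for $J$. We also need two published estimates, in which $h_F$ is the
stable Faltings height.
\begin{itemize}
\item Let $B$ be a polarised abelian variety over a number field $k$. The order of
$B(k)_{\rm tors}$, and $1/\hat h(Q)$ for non-torsion $Q\in B(k)$, are at most
$\big(2[k:\Q]\max(1,h_F(B))\big)^\kappa$. The exponent $\kappa\geq1$ is computable
from $\dim B$ and the degree of the polarisation. This is a weak form of the explicit
bounds of Gaudron and R\'emond \cite{GR}; see also \cite{BG}.
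\item The Jacobian of the normalisation of an irreducible plane curve $F=0$ over
$\Qb$ has $h_F\leq C'(1+h(F))$, where $C'$ is computable from $\deg F$. In genus
$\geq2$ this is R\'emond's bound for the theta height \cite{Rem}, combined with
Pazuki's comparison \cite{Paz}. In genus $1$ it follows from the usual comparison of
$h_F$ with the height of $j$.
\end{itemize}
Hence, for $t$ of degree $\delta$ and non-torsion $Q\in J_t(\K(t))$,
\begin{equation}\label{small}
\#J_t(\K(t))_{\rm tors}\leq\big(C\delta(1+h(t))\big)^\kappa,\qquad
\hat h(Q)\geq\big(C\delta(1+h(t))\big)^{-\kappa}.
\end{equation}

\subsection{New relations between residues}

If the numbers $b_j(t)$ are linearly independent over $\Q$, condition (i) says that
$\sigma(t)$ is torsion. This is the case for every transcendental $t$. There can be
infinitely many algebraic $t$ where the $b_j(t)$ become dependent. We control them
by looking for a small relation, as in \cite{Mas}.

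\begin{prop}\label{reson}
The elementary values which are not torsion values of $\sigma$ lie in a computable
finite set.
\end{prop}

\begin{proof}
Let $t$ be such a value. It is algebraic. The $\sigma_j(t)$ generate a nonzero
lattice $\Gamma$, of rank at most $m$, in $J_t(\K(t))\otimes\R$ with the norm
$\hat h^{1/2}$. Take a nonzero homomorphism $\lambda:\Gamma\to\Z$ and put
$a_j=\lambda(\sigma_j(t))$. The $a_j$ are not all zero, and (i) gives
$\sum a_jb_j(t)=0$.

Fix a nonconstant $z\in\mathcal O(S)$, and a nonzero polynomial $p$ such that the
$p(z)b_j$ are integral over $\K[z]$. The function $p(z)\sum a_jb_j$ is nonzero. Its
norm to $\K(z)$ is a nonzero polynomial of degree at most $C$ which vanishes at
$z(t)$. Its coefficients are fixed polynomials in the $a_j$. Therefore
\begin{equation}\label{rel}
[\K(t):\K]\leq C,\qquad h(t)\leq C\big(1+\log\max_j|a_j|\big).
\end{equation}
Now take for $\lambda$ a shortest nonzero vector of the dual lattice. By Minkowski's
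theorem, its length times the minimal length in $\Gamma$ is at most $m$. The minimal
length in $\Gamma$ is bounded below by \eqref{small}, and
$\hat h(\sigma_j(t))\leq C(1+h(t))$ by \eqref{tate}. So $|a_j|\leq C(1+h(t))^C$.
Then \eqref{rel} gives $h(t)\leq C\log(2+h(t))$, which bounds $h(t)$.
\end{proof}

\section{Conjugates of Torsion Values}

\subsection{The Betti map}\label{betti}

Let $U\subset S(\C)$ be a closed disc of radius at most $1/2$ for a local coordinate
$z\in\K(S)$, and let $\mathfrak a$ be the area form of the $z$-plane. Choose a
holomorphic basis $e_i(t)$ of the period lattice of $A_t$ over $U$, and write
$$\log\sigma(t)=\sum_{i=1}^{2mg}\beta_i(t)e_i(t),\qquad\beta_i(t)\in\R.$$
The real analytic map $\beta=(\beta_i)$ is the Betti map of $\sigma$ \cite{ACZ}. We
have $N\sigma(t)=0$ if and only if $N\beta(t)$ is integral. Applying $\bar\partial$
shows that $\sum e_i\,d\beta_i$ is a $(1,0)$-form. So $d\beta_t$, seen as a map to
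$\operatorname{Lie}A_t$, is $\C$-linear.

We call $\sigma$ \emph{moving} if $\beta$ is not constant, and $U$ \emph{regular} if
$d\beta$ has no zero on it. A constant section of a constant abelian scheme is not
moving. A moving section of an elliptic scheme has infinitely many torsion values,
because $\beta$ is open on a regular disc.

Let $\iota_n$ be the projective embedding of $\bar S$ obtained from
$t\mapsto(t,2^n\sigma(t))$ and the Segre map. Let $d_n$ be its degree, and $\alpha_n$
the pull-back of the Fubini--Study form. Curvature forms are normalised so that their
integral is the degree.

\begin{prop}\label{iota}
Suppose that $U$ is regular. For every $n$, we have $d_n\leq C4^n$, and
$\alpha_n\geq4^n\mathfrak a/C$ on $U$. Every algebraic torsion value satisfies
$h(t)\leq C$ and $h(\iota_n(t))\leq C$.
\end{prop}

\begin{proof}
The quartic duplication formulas give $d_{n+1}\leq4d_n+C$, so $d_n\leq C4^n$. The
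Betti coordinates of points of $A$ define a real analytic map
$A|_U\to(\R/\Z)^{2mg}$. It is computed from integrals of invariant differentials and
$A|_U$ is compact, so its derivative is bounded by $C$ for the Fubini--Study metric.
It sends $\iota_n(t)$ to $2^n\beta(t)$. Thus $2^n|d\beta|\leq C|d\iota_n|$ on $U$,
which gives the bound for $\alpha_n$. In particular $d_n\geq4^n/C$.

If $t$ is a torsion value, \eqref{tate} gives $h(\iota_n(t))\leq C_1(1+h(t))$ with
an integer $C_1$ independent of $n$. Fix one $n$ with $d_n>(C_1+1)\deg\bar S$. A
height attached to a divisor of positive degree is bounded below, so for this $n$ we
have $h(\iota_n(t))\geq(C_1+1)h(t)-C_2$ with $C_2$ computable. Hence
$h(t)\leq C_1+C_2$, and the bound for all $n$ follows.
\end{proof}

\subsection{Determinants at points outside a disc}

We show that an interpolation determinant is very small when its points avoid a
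disc. The tool is the family of Lagrange sections, familiar from the study of Fekete
points \cite{LO}. Their quotients have bounded degree, and such functions are almost
constant in logarithmic scale.

\begin{prop}\label{flat}
Let $\varphi\in\C(\bar S)$ be nonzero and of degree at most $\gamma+1$. There are
$c_\varphi\in\R$ and a set $Z_\varphi\subset\C$ of at most $C$ points such that, on $U$,
$$\big|\log|\varphi|-c_\varphi\big|\leq C+C\log^+\frac1{\dist(z,Z_\varphi)}.$$
The constant $C$ does not depend on $\varphi$.
\end{prop}

\begin{proof}
Consider $z^*\mathcal O(2\gamma+1)$ with the Fubini--Study metric. By Riemann--Roch,
it has a nonzero section vanishing on the polar divisor of $\varphi$. So
$\varphi=e^{c_\varphi}s_1/s_2$, where $s_1,s_2$ are sections of sup norm $1$.

Let $s$ be a section of sup norm $1$. Its norm $\operatorname{Nm}s$ under
$z:\bar S\to\PP^1$ is a nonzero binary form of degree $(2\gamma+1)\deg z$, and
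$\|\operatorname{Nm}s\|(z(p))\leq\|s(p)\|\leq1$. By compactness
$\sup\|\operatorname{Nm}s\|\geq1/C$, and $C$ is found by quantifier elimination. Now
$\|\operatorname{Nm}s\|$ is the product of the chordal distances to its roots and of
a constant, and this constant is at least $\sup\|\operatorname{Nm}s\|$. This bounds
$-\log\|s\|$ on $U$ in the required way. Take for $Z_\varphi$ the finite roots of
$\operatorname{Nm}s_1$ and $\operatorname{Nm}s_2$.
\end{proof}

\begin{prop}\label{det}
There is a computable $C_0$, depending only on $\bar S$, $z$ and $U$, with the
following property. Let $\LL$ be a line bundle on $\bar S(\C)$ with a smooth metric
of curvature $\alpha$, and let $V\subset U$ be a disc of radius $r$. Assume that
\begin{itemize}
\item $H^0(\LL)$ has dimension $q=\deg\LL+1-\gamma$, and a basis $s_1,\dots,s_q$
with $\sup\|s_i\|\leq1$;
\item for each point $p$ there is a section with $\|s(p)\|=\sup\|s\|=1$;
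\item $\alpha\geq\Theta r^{-2}\mathfrak a$ on $V$, where $\Theta\geq C_0\log(q/r)$.
\end{itemize}
Then for all $t_1,\dots,t_q$ outside $V$,
$$\big\|\det\big(s_i(t_j)\big)\big\|\leq q^{q/2}\exp(-\Theta^2/288).$$
\end{prop}

\begin{proof}
Let $\nu_2$ be the uniform probability measure on $V$, and $\nu_1$ the one on the
concentric disc $V'$ of radius $r/2$. The potential
$\chi(z)=\int\log|z-w|\,d(\nu_2-\nu_1)(w)$ vanishes outside $V$. It satisfies
$0\leq\chi\leq\log2$, and $\chi\geq\log2-3/8\geq1/4$ on $V'$. Let $s$ be a nonzero
section with $n_V(s)$ zeros in $V$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{pl}
\int\log\|s\|\,d\nu_1-\int\log\|s\|\,d\nu_2
=\int\chi\,\alpha-\sum_{p\in\dv s}\chi(p)\geq\frac\Theta6-n_V(s).
\end{equation}

Consider any points $t_1,\dots,t_q$ with nonzero determinant, of which at most
$k\leq\Theta/24$ lie in $V$. We claim that one of them can be moved so as to multiply
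the norm of the determinant by at least $e^{\Theta/12}$.

Let $\lambda_j$ be a section with $\lambda_j(t_i)=0$ for $i\neq j$ and
$\|\lambda_j(t_j)\|=1$. Moving $t_j$ to $p$ multiplies the norm of the determinant by
$\|\lambda_j(p)\|$. Besides the $q-1$ points $t_i$, the section $\lambda_j$ has
exactly $\gamma$ zeros, counted with multiplicity. So $n_V(\lambda_j)\leq k+\gamma$,
and $\varphi_j=\lambda_j/\lambda_1$ has degree at most $\gamma+1$. A section of sup
norm $1$ is a combination of the $\lambda_i$ with coefficients of modulus at most $1$.
The second assumption therefore gives $\max_i\|\lambda_i\|\geq1/q$ everywhere.

Apply Proposition \ref{flat} to each $\varphi_i$, and let $Z$ be the union of the
sets $Z_{\varphi_i}$. Choose $j$ with $c_{\varphi_j}$ maximal. On $V$ we get
$$\log\|\lambda_j\|\geq\max_i\log\|\lambda_i\|-C-C\log^+\frac1{\dist(z,Z)}.$$
The set where $\dist(z,Z)<\rho$ has $\nu_2$-measure at most $Cq\rho^2/r^2$.
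Integrating, we obtain $\int\log\|\lambda_j\|\,d\nu_2\geq-C\log(q/r)$. By \eqref{pl},
some $p\in V'$ satisfies
$$\log\|\lambda_j(p)\|\geq\frac\Theta6-k-\gamma-C\log(q/r)\geq\frac\Theta{12},$$
provided that $C_0$ is large enough. This proves the claim.

Start from points outside $V$. Each move puts at most one more point in $V$, so we
can make $\lfloor\Theta/24\rfloor+1$ moves. They multiply the norm by at least
$\exp(\Theta^2/288)$. By Hadamard's inequality, the final norm is at most $q^{q/2}$.
\end{proof}

\subsection{The degree bound}

\begin{proof}[Proof of Theorem \ref{thm3}]
The height bound is in Proposition \ref{iota}. Let $n$ be an integer to be chosen,
and put $\iota=\iota_n$, $d=d_n$. Give $\LL=\iota^*\mathcal O(d)$ the Fubini--Study
metric. For a smooth projective curve of degree $d$, the forms of degree $d$ cut out
a complete and nonspecial linear system \cite{GLP}. So $H^0(\LL)$ has a basis of
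$q=d^2+1-\gamma$ monomials $s_i$, each of norm at most $1$. Powers of linear forms
give the second assumption of Proposition \ref{det}. By Proposition \ref{iota}, the
curvature condition holds with $\Theta=d\,4^nr^2/C$.

Suppose that $\Theta\geq C_0\log(q/r)$ and $[\K(t):\K]>d^2$. No nonzero section of
$\LL$ vanishes at all the conjugates of $t$. So we can choose conjugates
$t_1,\dots,t_q$, and coordinate vectors $\mathbf p_j$ of $\iota(t_j)$ in a Galois
extension $\K'$ of $\K$, such that $\Delta=\det(s_i(\mathbf p_j))\neq0$. For a place
$v$ of $\K'$ put
$$\Delta_v=|\Delta|_v\Big/\prod_j\|\mathbf p_j\|_v^{\,d},$$
with the sup norm at finite places and the Euclidean norm at infinite ones. At finite
places $\Delta_v\leq1$, and at infinite places $\Delta_v\leq q^{q/2}$. Among the
embeddings $\K'\to\C$, a proportion $1/[\K:\Q]$ restrict to the identity on $\K$.
These send the $t_j$ to conjugates of $t$, which lie outside $V$, so Proposition
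\ref{det} applies to them. The product formula gives
$$\frac{\Theta^2}{288\,[\K:\Q]}\leq\frac q2\log q+qd\,\big(h(\iota(t))+C\big)\leq Cd^3.$$
Since $d\leq C4^n$, this implies $4^nr^4\leq C_3$ for a computable $C_3$.

Now take the least $n$ with $4^nr^4>C_4$, where $C_4\geq C_3$. Then
$\Theta\geq2^n/C$ and $\log(q/r)\leq C(n+1)$. So $\Theta\geq C_0\log(q/r)$ holds if
$C_4$ is large enough. We conclude that $[\K(t):\K]\leq d^2\leq C16^n\leq Cr^{-8}$.
\end{proof}

\section{Computation of Torsion Values}

\subsection{Discs without torsion values of given order}

Fix $\varepsilon>0$. Choose $e\geq1$ such that, with
$$\mu=\binom{e+3}{3},\qquad l=\big\lfloor\sqrt{\mu/2}\big\rfloor,$$
we have $\varepsilon l\geq2e$. This is possible because $l$ grows like $e^{3/2}$.

\begin{defi}
A \emph{certificate} for $\sigma$ consists of a regular disc $U$, three Betti
coordinates $\beta_1,\beta_2,\beta_3$ and an integer $k$, with the following property.
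The Taylor polynomials of order $k$, at the centre of $U$, of the monomials
$\phi_1,\dots,\phi_\mu$ of degree at most $e$ in $\beta_1,\beta_2,\beta_3$ are
linearly independent.
\end{defi}

Taylor expansions are in the two real variables $\operatorname{Re}z$ and
$\operatorname{Im}z$. A certificate exists when three Betti coordinates are
algebraically independent over $\R$. It can be verified numerically, since it only
involves non-vanishing conditions.

\begin{prop}\label{hole}
Given a certificate, one can compute $C$ such that, for every $N\geq1$, some disc
$V\subset U$ of radius at least $N^{-\varepsilon}/C$ contains no $t$ with $N\sigma(t)=0$.
\end{prop}

\begin{proof}
Put the centre of $U$ at $z=0$. Let $\rho=N^{-\varepsilon}/C_5$ with $C_5$ large, and
let $Y$ be the set of $t$ with $|z(t)|\leq\rho$ and $N\sigma(t)=0$. There are
$l(l+1)/2\leq\mu/2$ monomials of degree less than $l$ in two variables. So, after an
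orthogonal change of basis, at least half of the $\phi_i$ vanish to order $l$ at $0$.
For $t_1,\dots,t_\mu\in Y$ this gives
$$|\det(\phi_i(t_j))|\leq C\rho^{l\mu/2}<N^{-e\mu}.$$
The determinant lies in $N^{-e\mu}\Z$, so it is zero. Hence some function
$\phi=\sum c_i\phi_i$, with $\sum c_i^2=1$, vanishes on $Y$.

By the certificate, the Taylor polynomial of order $k$ of $\phi$ has a coefficient of
modulus at least $1/C$. Thus, for $|w|\leq1$,
$$\phi(\rho w)=p(w)+R(w),\qquad \deg p\leq k,\qquad \sup|p|\geq\rho^k/C,\qquad
|R|\leq C\rho^{k+1}.$$
For polynomials of degree at most $k$ we have $\sup|\nabla p|\leq C\sup|p|$ on the
unit disc. So $|p|\geq\frac12\sup|p|$ on some subdisc of radius $1/C$. None of these
constants depends on $C_5$. If $C_5$ is large enough, $\phi(\rho w)$ has no zero on
this subdisc, whose image is the required $V$.
\end{proof}

\subsection{Sections without a certificate}

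The next statement can be deduced from Andr\'e's normality theorem \cite{And}. We
give a direct proof from two classical results. Let $H=H_1(A_t,\Q)$.
\begin{itemize}
\item The monodromy representation on $H$ is semisimple, and its invariants are the
homology of the largest constant abelian subscheme of $A$. A local subsystem which is
a Hodge substructure in each fibre is the homology of an abelian subscheme
\cite[Section 4]{Del}.
\item The group of sections of an abelian scheme over $S_\C$, modulo the constant
sections of its constant part, is finitely generated (Lang--N\'eron, see \cite{Con}).
\end{itemize}

\begin{prop}\label{degen}
Suppose that no three Betti coordinates of $\sigma$ are algebraically independent.
After a base change, there are an abelian variety $A_0$ over $\Qb$, a point
$Q_0\in A_0(\Qb)$, an abelian scheme $E\to S$ of relative dimension at most $1$ with
a section $P$, a homomorphism $\psi:E\times A_0\to A$ with finite kernel and an
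integer $N\geq1$, such that
\begin{equation}\label{dec}
N\sigma=\psi(P,Q_0).
\end{equation}
If $E\neq0$, then $P$ is moving.
\end{prop}

\begin{proof}
Continuation along a loop transforms $\beta$ by an integral affine map of $H$. Let
$\mathcal G$ be the Zariski closure over $\Q$ of the group of these maps. After a base
change it is connected. Let $W\subset H$ be its subgroup of translations. By
semisimplicity $\mathcal G/W$ is reductive, so it has a rational fixed point in $H/W$.

The Zariski closure $\mathcal Z\subset H_\R$ of the image of $\beta$, continued to the
universal cover of $S$, is irreducible of dimension at most $2$. It is stable under
$\mathcal G$. Hence $\dim W\leq2$.

Suppose $\dim W=1$. The linear monodromy acts on $W$ by $\pm1$, hence trivially, by
connectedness. So $W\subset H_1(B,\Q)$, where $B$ is the constant part of $A$. Project
$A$ onto $B$, up to isogeny. Then $\sigma$ gives a morphism $\bar S\to B$, and
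$\mathcal G$ acts on $H_1(B,\Q)$ by the translations in the image of
$H_1(\bar S,\Q)$. This image is a Hodge substructure, so it has even dimension. But it
equals $W$, since the reductive group $\mathcal G/W$ has no nontrivial unipotent
quotient. This is a contradiction.

If $\dim W=2$, then $\mathcal Z$ is a coset of $W_\R$. So $\beta$ is not constant and
$d\beta$ takes values in $W_\R$. As $d\beta_t$ is $\C$-linear, $W_\R$ is a complex
line in $\operatorname{Lie}A_t$ for a dense set of $t$, hence for all $t$. So $W$ is
the homology of an elliptic subscheme $E\subset A$. If $W=0$, put $E=0$.

Let $\sigma'$ be the image of $\sigma$ in $A/E$. The rational fixed point in $H/W$
shows that a multiple $N\sigma'$ has a single-valued logarithm on $S$. Dividing this
logarithm by an integer $n$ gives a holomorphic section of the finite \'etale cover
$[n]^{-1}(N\sigma')$, and such a section is algebraic. So $N\sigma'$ is divisible by
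every $n$. By Lang--N\'eron it is a constant section of the constant part.

Poincar\'e reducibility now gives \eqref{dec}, after enlarging $N$. If $E\neq0$, then
$P$ is moving because $\sigma$ is. Finally, the cover of $S$, the abelian subschemes
and the homomorphisms are defined over $\Qb$. Specialising \eqref{dec} at an algebraic
point shows that $Q_0$ is algebraic.
\end{proof}

\subsection{The torsion algorithm}

\noindent\algo{TorsionValues}\\
\textsf{Input:} A family $X\to S$ and divisors $D_1,\dots,D_m$ of degree $0$.\\
\textsf{Output:} One of the three descriptions of Theorem \ref{thm2}.
\begin{enumerate}
\item Compute $A$, $\sigma$ and the exponent $\kappa$ of \eqref{small}. Put
$\varepsilon=1/(16\kappa)$.
\item Search in parallel for a certificate, and for a decomposition \eqref{dec}
together with, if $E\neq0$, a numerical proof that $P$ is moving. Stop at the first
success.
\item If a certificate was found, compute bounds for the degree and the height of the
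torsion values. Test all the points within these bounds and return case 1.
\item Otherwise test whether $Q_0$ is torsion. If it is not, return case 1 with $T$ empty.
\item Multiply \eqref{dec} by the order of $Q_0$. Return case 2 if $E=0$ and case 3 if
$E\neq0$, finding the $G_j$ and $\pi_j$ by enumeration.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm2}]
Step 2 terminates by Proposition \ref{degen}. The torsion tests of steps 3 and 4
concern one algebraic point $Q$ at a time. They can be done by computing the points
$2^nQ$ until they repeat or their height exceeds the bound given by \eqref{tate}.

Suppose that a certificate is found. Then $\sigma$ is not a torsion section, so its
torsion values are algebraic. Let $t$ be one of them, $\delta$ its degree and $N$ the
order of $\sigma(t)$. We have $h(t)\leq C$ by Proposition \ref{iota}, so
$N\leq C\delta^\kappa$ by \eqref{small}. At every conjugate of $t$, the section also
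has order $N$. So all the conjugates avoid the disc of Proposition \ref{hole}, and
Theorem \ref{thm3} gives
$$\delta\leq CN^{8\varepsilon}\leq C\delta^{1/2}.$$
This is the bound needed in step 3.

Suppose that a decomposition is found. As $\psi$ has finite kernel, $\sigma(t)$ is
torsion exactly when $P(t)$ and $Q_0$ both are. This justifies step 4. In step 5 we
have $N\sigma_j=\psi_j(P)$ with homomorphisms $\psi_j:E\to J$. By duality,
$\psi_j=\pi_j^*$ for a morphism $\pi_j:X\to E$; here we use that $X$ has a section
after a base change. So $ND_j-\pi_j^*((P)-(O))$ is principal on the generic fibre, and
the enumeration terminates. If $E\neq0$, then $T$ is infinite because $P$ is moving.
\end{proof}

\textbf{Example.} Take $\omega=dx/((x-2)y)$ on the superelliptic curve
$y^5=x(x-1)(x-t)$, of genus $4$. Under $y\mapsto\xi y$, with $\xi^5=1$, both $\omega$
and $\eta_{\Res\omega}$ transform like $1/y$, and no nonzero holomorphic differential
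does. So condition (ii) of Proposition \ref{crit} holds for every $t\neq0,1,2$. The
residues are the numbers $\xi/y(2)$, which acquire no new relation. The elementary
values are therefore exactly the torsion values. Condition (ii) cannot be relied on to
give finiteness, which is why Theorem \ref{thm2} is needed.

\section{Integration with Parameters}

\subsection{One parameter}

Suppose that \algo{TorsionValues} returns case 3. Let $w$ be a nonzero invariant
differential on $E$, and $\theta$ an algebraic differential with simple poles and
residue divisor $(P)-(O)$. After shrinking $S$,
$$\eta_{(P)-(O)}=\theta+v(t)\,w,$$
where $v$ is a real analytic function on $S(\C)$, computed from periods. Put
$$\Phi_0=N\omega-\sum_jb_j\Big(\frac{dG_j}{G_j}+\pi_j^*\theta\Big),\qquad
\Phi_1=\sum_jb_j\,\pi_j^*w.$$
These are holomorphic differentials on the fibres, and they depend algebraically on
$t$. In case 2 we use the same formulas with $\pi_j^*=0$, so that $\Phi_1=0$.

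\begin{prop}\label{phi}
Every elementary value satisfies $\Phi_0(t)=v(t)\Phi_1(t)$, and every torsion value
of $\sigma$ satisfying this equation is elementary. If $\Phi_1\neq0$, the equation
does not hold identically on any disc.
\end{prop}

\begin{proof}
The identities of Theorem \ref{thm2} give
$N\eta_{D_j}=dG_j/G_j+\pi_j^*(\theta+vw)$. Hence
$N(\omega-\eta_{\Res\omega})=\Phi_0-v\Phi_1$, and the first two assertions follow from
Proposition \ref{crit}.

If $\Phi_1\neq0$ and the equation holds on a disc, then $v$ is holomorphic on a
smaller disc. There the periods of $\theta+vw$ are holomorphic and purely imaginary,
hence constant. Normalise the periods of $w$ to $1,\tau$, and write those of
$\theta+vw$ as $2\pi ia,2\pi ib$. Riemann's bilinear relation gives
$\int_O^Pw=b-\tau a$ modulo periods. So $b,-a$ are Betti coordinates of $P$. They are
constant, whereas $P$ is moving.
\end{proof}

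\noindent\algo{ParametricIntegrate}\\
\textsf{Input:} A family $\omega$ with one parameter.\\
\textsf{Output:} Its set of elementary values.
\begin{enumerate}
\item Put $L=\Sigma=\emptyset$. Perform the Hermite reduction of Section
\ref{hermite}. If it is impossible, add to $L$ the finitely many exceptional $t$ and
go to step 6.
\item Compute the $b_j$ and $D_j$. Add to $L$ the finite set of Proposition \ref{reson}.
\item Run \algo{TorsionValues}. In case 1, add $T$ to $L$ and go to step 6. Otherwise
compute $\Phi_0$ and $\Phi_1$.
\item If $\Phi_1=0$, put $\Sigma=T$ when $\Phi_0=0$, add the zeros of $\Phi_0$ to $L$
when $\Phi_0\neq0$, and go to step 6.
\item Find a regular disc $U$ on which $\Phi_0-v\Phi_1$ has no zero. Add to $L$ all the
points satisfying the bounds of Theorem \ref{thm3} for $V=U$.
\item Apply the Risch--Trager algorithm at the points of $L$ and at the points lost in
base changes. Return those which are elementary, together with $\Sigma$, as a subset
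of the original curve $S$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm1}]
Step 5 is reached only in case 3, where $\sigma$ is moving. By Proposition \ref{phi}
the disc exists, and a numerical search finds it. All the other steps terminate by the
previous sections.

The points of $\Sigma$ are elementary by Proposition \ref{phi}. Conversely, let $t$ be
an elementary value which was not lost in a base change. If $t\notin T$, it is put in
$L$ at step 1 or 2. If $t\in T$ and step 5 is not reached, it lies in $L$ or in
$\Sigma$. Suppose that $t\in T$ and step 5 is reached. Then $t$ is algebraic. Applying
automorphisms of $\C$ over $\K$ to the identity of Definition 1 shows that all the
conjugates of $t$ are elementary values. By Proposition \ref{phi}, none of them lies
in $U$. So $t\in L$ by Theorem \ref{thm3}.

The output is thus exactly the set of elementary values. It has form 1 if $\Sigma$ is
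empty. Otherwise it has form 2 or 3, according to the case returned by
\algo{TorsionValues}.
\end{proof}

Form 3 occurs only when $\Phi_0=\Phi_1=0$ and some $\pi_j$ is not constant. If $E$ has
no complex multiplication, homomorphisms $J\to E$ which are independent over $\Z$ have
independent differentials. As the $b_j$ are independent over $\Q$, this would force
$\Phi_1\neq0$. So $E$ has complex multiplication, as found in \cite{MZ}.

\medskip
\textbf{Example} (see \cite{MZ}). Take $\omega=x\,dx/((x^2-t^2)y)$ on $y^2=x^3-x$. Let
$P=(t,y_t)$, $w=dx/y$ and $\theta'=y_t\,w/(x-t)$, whose residue divisor is $(P)-(-P)$.
With $\pi(x,y)=(-x,iy)$, we have
$$2y_t\,\omega=\theta'+i\,\pi^*\theta',\qquad w+i\,\pi^*w=0.$$
The multiple of $w$ which normalises $\theta'$ cancels. So every $t\neq0,\pm1$ for
which $P$ is torsion is an elementary value.

\subsection{Several parameters}\label{several}

Elliptic curves have long been used to give Diophantine definitions of integers, see
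\cite{Poo}. Here condition (i) of Proposition \ref{crit} provides direct access to the
coefficients of a linear relation between points.

Fix an elliptic curve $E:y^2=R(x)$ over $\Q$ of rank at least $12$ \cite{Mes}, and let
$E^\circ$ be its affine part. For $Q=(x_Q,y_Q)\in E^\circ$ put
$$\theta_Q=\frac{y_Q\,dx}{(x-x_Q)\,y}.$$
It has only simple poles, and its residue divisor $(Q)-(-Q)$ has class $2Q$. The
holomorphic differentials are the multiples of $dx/y$. So Proposition \ref{crit} gives
\begin{equation}\label{lin}
\sum_i c_i\theta_{Q_i}+s\,\frac{dx}y\ \text{ is elementary for some }s\in\C
\iff\sum_i c_i\otimes Q_i=0\ \text{ in }\C\otimes_\Z E(\C).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $P_0,\dots,P_{11}$ be part of a basis of $E(\Q)$ modulo torsion, and put
$k=\Q(\sqrt2)$. The group $E(\Qb)$ has infinite rank \cite{FJ} and $E(k)$ has finite
rank. So we can fix $R_1,\dots,R_{13}\in E(\Qb)$ which are linearly independent modulo
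$E(k)$. The parameters are
$$(u_1,\dots,u_{11},Q,Q',s)\in\mathbb A^{11}\times E^\circ\times E^\circ\times\mathbb A^1.$$
Write $u_{12}=x_Q$ and $u_{13}=y_Q$. To a polynomial $p\in\Z[u_1,\dots,u_{11}]$ attach
the family
$$\omega=\theta_{P_0}-\theta_Q+\sum_{j=1}^{11}u_j\theta_{P_j}
+\sqrt2\,\Big(\sum_{j=1}^{13}u_j\theta_{R_j}-\theta_{Q'}\Big)
+\big(s+p(u)\,x\big)\frac{dx}y.$$
We show that it has an elementary value if and only if $p$ has a zero in $\Z^{11}$.
The latter problem is undecidable, by Sun's refinement \cite{Sun} of Matiyasevich's theorem.

Suppose that $\omega$ is elementary. If $p(u)\neq0$, its only multiple pole is a double
pole at $O$. This pole cannot be removed by an exact differential, since no function on
$E$ has a single simple pole. So $p(u)=0$, and \eqref{lin} gives
\begin{equation}\label{code}
1\otimes(P_0-Q)+\sum_{j=1}^{11}u_j\otimes P_j
+\sum_{j=1}^{13}\sqrt2\,u_j\otimes R_j-\sqrt2\otimes Q'=0.
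\end{equation}
Project the first factor to $\C/k$. The points $P_1,\dots,P_{11},R_1,\dots,R_{13}$ are
independent, so every $u_j$ lies in $k$. In particular $Q\in E(k)$. Write
$u_j=u_j'+u_j''\sqrt2$ with $u_j',u_j''\in\Q$. The coefficient of $1$ in \eqref{code} is
$$P_0-Q+\sum_{j=1}^{11}u_j'P_j+2\sum_{j=1}^{13}u_j''R_j=0\quad\text{in }\Q\otimes E(\C).$$
Independence modulo $E(k)$ gives $u_j''=0$ for all $j$. So $Q\in E(\Q)$, and
$Q=P_0+\sum_{j\leq11}u_jP_j$ in $\Q\otimes E(\Q)$. As the $P_j$ are part of a basis,
$u_1,\dots,u_{11}$ are integers.

Conversely, let $u\in\Z^{11}$ be a zero of $p$. Put $Q=P_0+\sum_{j\leq11}u_jP_j$. This
rational point is not torsion, so it lies in $E^\circ$ and $u_{13}\neq0$. As $E(\Qb)$ is
divisible, it has a point $Q'$ equal to $\sum_{j\leq13}u_jR_j$ in $\Q\otimes E(\Qb)$.
This point is not torsion either, so $Q'\in E^\circ$. Then \eqref{code} holds, and
\eqref{lin} provides $s$.
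\end{proof}

The simpler family $\theta_{P_0}-\theta_Q+u_1\theta_{P_1}+u_2\theta_{P_2}+s\,dx/y$,
with $(u_1,u_2)$ restricted to an affine plane curve, has three parameters. By
\eqref{lin}, it has an elementary value exactly when this curve has a rational point.
So an algorithm for three parameters would decide the existence of rational points on
curves.

\section{Conclusion}

Davenport's problem is decidable for one parameter and undecidable for fourteen. The
case of two parameters remains open, and the case of three contains the problem of
rational points on curves. The algorithms above rely on enumeration and on very large
constants. We have not implemented them and we claim no complexity bound. The
dependence on $r$ in Theorem \ref{thm3} is polynomial, and so is the dependence on the
degree and the height in \eqref{small}. It is therefore natural to ask whether, in
fixed genus, the whole computation can be done in polynomial time, as it can for two
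sections of an elliptic scheme \cite{Bin}. This would require quantitative versions of
the two numerical searches, for a certificate and for a disc where the remainder of the
first kind does not vanish.

\end{document}
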